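\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\RP}{{\bf R}P}
\newcommand{\Sign}{\operatorname{Sign}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Map}{\operatorname{Map}}

\title[Exotic structures and a problem of Besse]{Exotic projective planes, exotic spheres and a problem of Besse on closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every Eells-Kuiper octonionic projective plane has a metric whose geodesics through some point are all simple, closed and of equal length. This extends a theorem of Tang and Zhang from dimension $8$ to dimension $16$. We also show that an odd dimensional homotopy sphere with such a metric has order dividing $4$, and dividing $2$ if the dimension is not of the form $2^j-3$. This excludes $26$ of the $27$ oriented exotic $7$-spheres, and answers negatively Besse's question whether a manifold which is Blaschke at a point always has such a metric. The main step is a proof that every Lagrangian homotopy sphere in $T^*S^{4k-1}$, $k\ge2$, is diffeomorphic to the standard sphere.
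\end{abstract}
\maketitle

\section{Introduction}

An abundance of closed geodesics strongly restricts the cohomology of a manifold. Much less is known about its effect on the smooth structure. In this paper we prove an existence theorem and a non-existence theorem for metrics whose geodesics through one point are all closed.

Let $p$ be a point of a closed manifold $M$. Following \cite{Be}, a Riemannian metric on $M$ is an \emph{$SC^p$ structure} if every geodesic starting at $p$ is periodic and simple, with a length $l$ independent of the geodesic. The basic examples are the compact symmetric spaces of rank one. By the Bott-Samelson theorem \cite[Chapter 7]{Be}, every example has the cohomology ring of one of them.

Suppose that $M$ is obtained by gluing a disk $D^n$ to the disk bundle of a Euclidean vector bundle. By a construction of Weinstein \cite[Appendix C]{Be}, $M$ has a metric which is \emph{Blaschke at the center $p$ of the disk}: all geodesics from $p$ reach the cut locus at the same distance. B\'erard-Bergery \cite[Theorem 1]{BB} proved that $M$ has an $SC^p$ structure if the gluing map carries the antipodal map of $S^{n-1}$ to the fiberwise antipodal map. In this way he found an exotic $10$-sphere with an $SC^p$ structure. Two problems arise.
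\begin{enumerate}
\item[(A)] \emph{Which Eells-Kuiper projective planes have an $SC^p$ structure?}
\item[(B)] \emph{Does every manifold which is Blaschke at a point have an $SC^p$ structure?}
\end{enumerate}
Problem (A) was posed in dimension $8$ in \cite{BB} and \cite[0.15]{Be}, and (B) is from \cite[p.~143]{Be}. Tang and Zhang \cite{TZ} used $\eta$-invariants to show that all the $8$ dimensional planes have $SC^p$ structures, which gave evidence for a positive answer to (B). The $16$ dimensional case of (A) remained open (cf. \cite[Section 19]{Mc}), as did (B). Our aim is to settle both problems.

We first recall the $16$ dimensional planes. Identify $\R^8$ with the octonions. For $h\in\Z$, let $\xi_h$ be the vector bundle over $S^8$ with characteristic map $f_h(u)v=u^hvu^{1-h}$, where $u\in S^7$ and $v\in\R^8$. Its Euler number is $1$, and $p_2(\xi_h)[S^8]=\pm6(2h-1)$. Let $N_h$ be its disk bundle, $M_h=\partial N_h$, and $\tau_h$ the fiberwise antipodal map. The homotopy sphere $M_h$ is diffeomorphic to $S^{15}$ exactly when
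\begin{equation}\label{cong}
h(h-1)\equiv0\mod 2^7\cdot127 .
\end{equation}
The Eells-Kuiper octonionic projective planes are the manifolds $N_h\cup_\sigma D^{16}$, where $h$ satisfies \eqref{cong} and $\sigma:M_h\to S^{15}$ is a diffeomorphism \cite{EK1}. By Kramer and Stolz \cite{KS}, the diffeomorphism type does not depend on $\sigma$.

\begin{thm}\label{A}
If $h$ satisfies \eqref{cong}, then $M_h/\tau_h$ is diffeomorphic to $\RP^{15}$.
\end{thm}

So $\sigma$ can be chosen equivariant, and B\'erard-Bergery's criterion applies. Together with \cite{TZ}, this solves (A).\footnote{By \cite{EK1}, a manifold as in Corollary \ref{corA} has dimension $2$, $4$, $8$ or $16$, and in the last two cases it is one of the planes above or of \cite{TZ}. In dimension $2$ it is $\RP^2$. In dimension $4$ it is ${\bf C}P^2$, since the $2$-handle is attached along the unknot by \cite{GL}.}

\begin{cor}\label{corA}
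Every closed connected manifold admitting a Morse function with exactly three critical points has an $SC^p$ structure.
\end{cor}

We turn to (B). Let $\Theta_n$ be the group of oriented homotopy $n$-spheres, and $bP_{n+1}$ the subgroup of those bounding parallelizable manifolds \cite{KM}. For $n\ge5$, every element of $\Theta_n$ is a union of two disks, so it has a metric which is Blaschke at a point.

\begin{thm}\label{B}
Let $n\ge7$ be odd, and suppose that $\Sigma\in\Theta_n$ has an $SC^p$ structure. Then $2\Sigma=0$, except possibly when $n=2^j-3$ and $2\Sigma$ is the Kervaire sphere. In all cases $4\Sigma=0$.
\end{thm}

\begin{cor}\label{corB}
{\rm(i)} The answer to {\rm(B)} is negative in every dimension $4k-1\ge7$. In $\Theta_7\cong\Z_{28}$, no class other than $0$ and $14$ has an $SC^p$ structure.

{\rm(ii)} Let $\Sigma\in\Theta_n$, $n\ge5$, have odd order. Then $\Sigma$ has an $SC^p$ structure if and only if $n$ is even or $\Sigma$ is the standard sphere.
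\end{cor}

In particular, the spheres excluded by Theorem \ref{B} have no Zoll metric, that is, no metric all of whose geodesics are simple, closed and of equal length. To our knowledge, no exotic sphere was previously known to be excluded, even for Zoll metrics.

We prove Theorem \ref{B} by turning an $SC^p$ structure on $\Sigma$ into a Lagrangian embedding of $\Sigma\#\Sigma$ in $T^*S^n$. Abouzaid \cite{Ab} for $n\equiv1$, and Ekholm, Kragh and Smith \cite[Theorem 2.1]{EKS} for $n\equiv3$ mod $4$, proved that
\begin{equation}\label{bP}
\text{every Lagrangian homotopy sphere in $T^*S^n$ lies in $bP_{n+1}$}
\end{equation}
when $n\ge5$ is odd. This gives no information for $n=7$. Further restrictions on the class in $\Theta_n/bP_{n+1}$ were obtained with generating functions in \cite{AACK,Al}, and \cite{Al} records as open the question whether such a sphere must be standard. We prove the following.

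\begin{thm}\label{C}
For $k\ge2$, every Lagrangian homotopy sphere in $T^*S^{4k-1}$ is diffeomorphic to $S^{4k-1}$.
\end{thm}

\begin{rem}
We do not obtain the complete list of homotopy spheres with an $SC^p$ structure. For odd $n$ we do not decide the nonzero classes allowed by Theorem \ref{B}, and for even $n$ we do not decide the classes outside $2\Theta_n$. In dimension $7$, exactly one manifold remains undecided.
\end{rem}

Section 2 contains the proof of Theorem \ref{A}. In Section 3 we deduce Theorem \ref{B} and Corollary \ref{corB} from Theorem \ref{C}. Section 4 gives a vanishing lemma for the signature, which is used in Section 5 to prove Theorem \ref{C}.

\section{A proof of Theorem \ref{A}}

Write $Q_h=M_h/\tau_h$ and $P=\RP^7$. Then $Q_h$ is a $P$-bundle over $S^8$, and $Q_0=\RP^{15}$. Being the quotient of a homotopy sphere by a free involution, $Q_h$ admits a homotopy equivalence $f:Q_h\to Q_0$ of degree one. Octonionic conjugation identifies $Q_h$ with $Q_{1-h}$. So by \eqref{cong} we may assume that
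\[
h=128m,\qquad m\in\Z .
\]
Wermelinger \cite{We} computed the Browder-Livesay and Eells-Kuiper invariants of $Q_h$, and left its normal invariant undetermined. This is the missing ingredient, and we treat it first.

We use the groups $\pi_{14}(S^7)=\Z_{120}$ and $\pi_{15}(G/O)=\Z_2$. Since $P$ is parallelizable, its top cell splits off stably. By the Freudenthal theorem,
\begin{equation}\label{split}
S^r\wedge P\simeq(S^r\wedge\RP^6)\vee S^{r+7}\qquad(r\ge6).
\end{equation}
The identity map of $S^r\wedge\RP^6$ has order $8$, by Toda \cite{To} (see also \cite{Mu}).

\begin{lem}\label{normal}
The normal invariant of $f$ in $[Q_0,G/O]$ vanishes.
\end{lem}

\begin{proof}
The groups $H^i(Q_0;\pi_i(G/O))$ are finite $2$-groups, hence so is $[Q_0,G/O]$. It therefore suffices to work in $[Q_0,\Gamma]$, where $\Gamma=(G/O)_{(2)}$. Recall that normal invariants with values in $\Gamma$ are defined for degree one equivalences of $2$-localizations, since these identify the $2$-local Spivak fibrations. They are homotopy invariant and compatible with gluing, as in the integral case (cf. \cite{Su,TW}). By obstruction theory, maps $Q_h\to(Q_0)_{(2)}$ which are bijective on $\pi_1$ are classified by their degree. So we may replace $f$ by any $2$-local equivalence of degree one.

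\emph{Step 1: a fiberwise equivalence.} Define $\rho:S^7\to SO(8)$ by $\rho(u)v=uvu^{-1}$. Any two octonions generate an associative algebra, so $f_h=f_0\rho^h$.

Odd maps $g:S^7\to S^7$ correspond bijectively to maps $P\to S^7$, by $[v]\mapsto g(v)v^{-1}$. Under this correspondence $\rho$ defines an element of
\[
[S^7\wedge P,S^7]=[S^7\wedge\RP^6,S^7]\oplus\pi_{14}(S^7),
\]
and this group is annihilated by $120$. Hence $120\rho=0$ in $\pi_7(\Map(P,P),{\rm id})$.

Let $\mathcal G$ be the identity component of the space of self-equivalences of $P_{(2)}$. Then $8\rho=0$ in $\pi_7(\mathcal G)$, so there is $y\in\pi_8(\mathcal G,SO(8))$ with $\partial y=8\rho$. Put $K=(D^8\times P)/(S^7\times P)$. An element of $\pi_8(\mathcal G,SO(8))$ gives a $2$-local self-equivalence of $D^8\times P$ which is a diffeomorphism on the boundary. Taking normal invariants gives a map
\[
\pi_8(\mathcal G,SO(8))\longrightarrow[K,\Gamma].
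\]
It is a homomorphism, as both sums are given by juxtaposition in $D^8$. Let $\theta$ be the image of $y$.

The manifold $Q_h$ consists of two copies of $D^8\times P$ glued by $f_h$. Use $16m\,y$, whose boundary is $h\rho$, on the first copy, and the identity on the second. This gives a $2$-local equivalence $Q_h\to Q_0$ of degree one. Its normal invariant is $16m\,c^*\theta$, where $c:Q_0\to K$ collapses the second copy.

\emph{Step 2: $16\,c^*\theta=0$.} Consider the cofiber sequence
\[
P\longrightarrow Q_0\overset{c}{\longrightarrow}K\longrightarrow S^1\wedge P .
\]
Compose the last map with the collapse onto the top cell. This gives $b:K\to S^8$ with $b\circ c$ null-homotopic. Since $H_7(Q_0;\Z)=\Z_2$, the map $b$ has degree $\pm2$ on the bottom cell $S^8\subset K$, and we may take the sign to be $+$.

The class $\theta'=2\theta-b^*(\theta|_{S^8})$ vanishes on $S^8$, so it comes from $K/S^8=S^8\wedge P$. By \eqref{split}, the group
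\[
[S^8\wedge P,\Gamma]=[S^8\wedge\RP^6,\Gamma]\oplus\pi_{15}(\Gamma)
\]
is annihilated by $8$. Therefore $16\,c^*\theta=8\,c^*\theta'=0$.
\end{proof}

By Lemma \ref{normal}, there is a normal cobordism $U$ from $f$ to the identity. Its surgery obstruction lies in $L_{16}(\Z[\Z_2])\cong\Z\oplus\Z$. This group is detected by the signatures of the two eigenspaces of the deck transformation $\tau$ on $H^8(\widetilde U;\Q)$ \cite[Theorem 13A.1]{Wa}.

Cap off the double cover $\widetilde U$ with $N_h$ and $N_0$, and apply the $G$-signature theorem \cite{AS}. For each cap, the equivariant signature equals the self-intersection number of the fixed sphere $S^8$. Hence $\Sign(\widetilde U,\tau)=0$, that is, the two signatures agree. So the obstruction comes from $L_{16}(\Z)$, and
\begin{equation}\label{sum}
Q_h\cong\RP^{15}\#\Sigma\quad\text{for some }\Sigma\in bP_{16}.
\end{equation}

We determine $\Sigma$ by the method of \cite{TZ}. The Eells-Kuiper invariant $\mu\in\Q/\Z$ is additive under connected sums and injective on $bP_{16}$ \cite{EK2}. The $\eta$-invariant computation of \cite{TZ} was carried out in dimension $15$ in \cite[Section 4.3]{We}. For the two spin structures of $Q_h$ it gives
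\begin{equation}\label{mu}
\mu(Q_h)\equiv\frac{h(h-1)}{2^8\cdot127}\pm\frac{2h-1}{2^9}\mod\Z .
\end{equation}
The first term is half of the characteristic number defining $\mu(M_h)$. The second is half of the fixed point term $\pm p_2(\xi_h)[S^8]/(2^9\cdot3)$ of the Dirac operator.

By \eqref{cong}, $m(h-1)/127$ is an integer, and it has the parity of $m$. So the first term of \eqref{mu} is congruent to $m/2$, while the second is $\pm(m/2-2^{-9})$. Thus the two values of $\mu(Q_h)$ are $\pm2^{-9}$, as for $Q_0$. By \eqref{sum}, translation by $\mu(\Sigma)$ preserves the set $\{\pm2^{-9}\}\subset\Q/\Z$. This forces $\mu(\Sigma)=0$, and Theorem \ref{A} follows.

\section{Theorem \ref{B} and Lagrangian spheres}

Write $S=S^{n-1}$, and let $A$ be its antipodal map. For $n\ge6$, the map $\phi\mapsto\Sigma_\phi=D^n\cup_\phi D^n$ is an isomorphism $\pi_0\Diff^+(S)\to\Theta_n$. Conjugating $\phi$ by $A$ multiplies $\Sigma_\phi$ by $\deg A=(-1)^n$.

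\begin{prop}\label{lag}
Let $n\ge7$ be odd. If $\Sigma\in\Theta_n$ has an $SC^p$ structure, then $\Sigma\#\Sigma$ has a Lagrangian embedding in $T^*S^n$.
\end{prop}

\begin{proof}
Identify $S$ with the unit sphere in $T_p\Sigma$, and let $\gamma_v$ be the geodesic with initial vector $v\in S$. Periodicity gives $\gamma_v(l-t)=\gamma_{-v}(t)$. Also $\gamma_v(t)\ne p$ for $0<t<l$. By compactness, for small $\epsilon>0$ all the arcs $\gamma_v([\epsilon,l-\epsilon])$ avoid the open ball of radius $\epsilon$ about $p$.

By the $h$-cobordism theorem, we may identify the complement of this ball with the unit disk $D^n\subset\R^n$. Define $\phi\in\Diff(S)$ by $\phi(v)=\gamma_v(\epsilon)$. We may assume that $\phi$ preserves the orientation. Then $\Sigma=\pm\Sigma_\phi$.

For $\epsilon\le t\le l-\epsilon$, put $x_t(v)=\gamma_v(t)\in D^n$. Let $u_t(v)\in S$ be the Euclidean unit vector for which $\langle u_t(v),\cdot\rangle$ is a positive multiple of $g(\dot\gamma_v(t),\cdot)$, where $g$ is the given metric. The map $(x_t,u_t):S\to D^n\times S$ is an embedding, because the geodesic flow consists of diffeomorphisms. By the Gauss lemma, $\langle u_t,dx_t\rangle=0$. Apply the hodograph transformation
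\[
z_t=\langle x_t,u_t\rangle,\qquad y_t=x_t-z_tu_t\in T_{u_t}S\cong T^*_{u_t}S .
\]
Then $dz_t=\langle y_t,du_t\rangle$. So $(u_t,y_t,z_t):S\to T^*S\times\R$ is an isotopy of Legendrian embeddings. The geodesics cross $\partial D^n$ orthogonally, inward at time $\epsilon$ and outward at time $l-\epsilon$. Hence the isotopy starts at $v\mapsto(-\phi(v),0,-1)$ and ends at $v\mapsto(\phi(-v),0,1)$.

Add a function of $t$ to $z_t$, reparametrize the time, and precompose with $(A\phi)^{-1}$. We obtain a Legendrian isotopy $(u_s,y_s,z_s)$, $s\in\R$, which is $v\mapsto(v,0,0)$ for $s\le0$ and $v\mapsto(\psi(v),0,0)$ for $s\ge1$. Here
\[
\psi=\phi\circ A\phi^{-1}A,\qquad\text{so that}\qquad\Sigma_\psi=2\Sigma_\phi,
\]
since $n$ is odd.

We now use a standard way of turning an isotopy into a concordance (cf. \cite{Ch}). For $\lambda>0$, define a map $S\times\R\to T^*S\times T^*\R$ by
\[
(v,s)\longmapsto\Big(u_s,\ e^{\lambda s}y_s;\ \ s,\ e^{\lambda s}\big(\lambda z_s+\dot z_s-\langle y_s,\dot u_s\rangle\big)\Big).
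\]
It pulls the Liouville form back to $d(e^{\lambda s}z_s)$. For fixed $s$ it becomes, after rescaling the cotangent coordinates,
\[
\big(u_s,\ y_s,\ z_s+\lambda^{-1}(\dot z_s-\langle y_s,\dot u_s\rangle)\big).
\]
For large $\lambda$ this is an embedding for all $s$. So we have a Lagrangian embedding in $T^*(S\times\R)$, whose image is the zero section for $s\le0$ and for $s\ge1$. Regard $S\times\R$ as $S^n$ minus two points, and add these points to the image. The result is a Lagrangian submanifold of $T^*S^n$ diffeomorphic to $\Sigma_\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}, assuming Theorem \ref{C}]
If $n\equiv3$ mod $4$, Proposition \ref{lag} and Theorem \ref{C} give $2\Sigma=0$. If $n\equiv1$ mod $4$, then \eqref{bP} gives $2\Sigma\in bP_{n+1}$. This group has order at most two and is generated by the Kervaire sphere, so $4\Sigma=0$. If moreover $n\ne2^j-3$, it is a direct summand of $\Theta_n$ by Brumfiel \cite{Br}, and so $2\Sigma=0$.
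\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
Part (i) follows because $bP_{4k}$ is cyclic of order at least $28$. For odd $n$, part (ii) follows from Theorem \ref{B} and $\Theta_5=0$. For even $n$ we use the construction of B\'erard-Bergery. As $\Sigma$ has odd order, we can write $\Sigma=2\Sigma_\phi$ with $\phi$ supported in an open hemisphere. The diffeomorphism $\phi\circ A\phi A$ commutes with $A$ and represents $\Sigma$. Hence \cite[Theorem 1]{BB} applies.
\end{proof}

\section{A vanishing lemma for the signature}

In this section homology has rational coefficients. Let $B$ be a compact oriented manifold of dimension $4k$, and $\pi:E\to B$ an oriented smooth bundle with closed fibers of dimension $d$. Let $F:E\to\R$ be smooth. We assume that, over a collar of $\partial B$, both $E$ and $F$ are pulled back from $\partial B$.

Assume also that the fiberwise differential $d^vF$ is transverse to the zero section, and let $W$ be its zero set. Along $W$, the derivative of $d^vF$ gives an isomorphism
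\begin{equation}\label{frame}
TW\oplus T^vE\cong\pi^*TB\oplus T^vE,
\end{equation}
which orients $W$. At $z\in W$, the covector $dF$ is the pull-back of a covector $\alpha(z)\in T^*B$. Put
\[
X=E\times_BE,\qquad Y=\partial X,\qquad\Phi(z,z')=F(z)-F(z'),\qquad q=d+2k .
\]
Thus $\dim X=2q$. The critical points of $\Phi$ are the pairs $z,z'\in W$ with $\alpha(z)=\alpha(z')$. We call those with $z\ne z'$ \emph{chords}.

The function $\Phi$ is the usual difference function of a generating family (cf. \cite{FR}). It changes sign under the involution $\iota(z,z')=(z',z)$, and $W$ is the self-intersection of the fixed set of $\iota$. The next lemma is modeled on the $G$-signature theorem for involutions \cite{AS}.

\begin{lem}\label{sign}
Assume that
\begin{enumerate}
\item[(a)] $\Phi\ne0$ at every chord;
\item[(b)] at every chord in $Y$, the Hessian of $\Phi|_Y$ has either more than $q$ negative eigenvalues or fewer than $q$ nonpositive eigenvalues;
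\item[(c)] $H_q(X)=0$ and $H_{2k}(\partial W)=0$.
\end{enumerate}
Then $\Sign(W)=0$.
\end{lem}

\begin{proof}
Embed $W$ in $X$ diagonally. In local coordinates $x$ on $B$ and $w\pm\zeta/2$ on the two fibers,
\[
\Phi=\langle\partial_wF(x,w),\zeta\rangle+O(|\zeta|^3).
\]
Use \eqref{frame} to identify the normal bundle of $W$ in $X$ with $T^vE\oplus T^vE$. Then the Hessian of $\Phi$ is $2\langle u,\zeta\rangle$, and $\iota(u,\zeta)=(u,-\zeta)$. So $W$ is a nondegenerate critical manifold of index $d$. Its negative bundle $\nu_-=\{(u,-u)\}$ is oriented, and its positive bundle is $\nu_+=\iota\nu_-$.

By (a), there is $\epsilon>0$ such that $W$ is the whole critical set in $X_0=\Phi^{-1}[-\epsilon,\epsilon]$. Write $X^a=\{\Phi\le a\}$ and $Y^a=Y\cap X^a$. For a metric which is a product near $Y$, the gradient of $\Phi$ is tangent to $Y$. So Morse-Bott theory and the Thom isomorphism give
\[
V:=H_q(X^\epsilon,X^{-\epsilon})=H_q(X_0,\Phi^{-1}(-\epsilon))\cong H_{2k}(W).
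\]
In the same way $H_q(Y^\epsilon,Y^{-\epsilon})\cong H_{2k}(\partial W)=0$. By (b), a small Morse perturbation of $\Phi|_Y$ has no critical point of index $q$ above the level $\epsilon$. Hence $H_q(Y,Y^\epsilon)=0$, and therefore
\begin{equation}\label{Y}
H_q(Y,Y^{-\epsilon})=0 .
\end{equation}

For $\xi,\xi'\in V$ we have $\iota_*\xi'\in H_q(X_0,\Phi^{-1}(\epsilon))$. So the intersection number
\[
\beta(\xi,\xi')=\xi\cdot\iota_*\xi'
\]
is defined. If $\xi,\xi'$ correspond to transverse cycles $a,a'$ in $W$, then $\xi$ and $\iota_*\xi'$ are represented by the disk bundles of $\nu_-|_a$ and $\nu_+|_{a'}$. These meet exactly in $a\cap a'$. The description of $\nu_\pm$ above is the same at all points of $W$, so the local intersection numbers in $X$ and in $W$ differ by a sign depending only on $k$ and $d$. Thus $\beta$ is the intersection form of $W$, up to an overall sign.

Let $I\subset V$ be the image of $H_q(X^\epsilon)$. It suffices to show that $I=I^\perp$. For $\xi,\xi'\in I$, the number $\beta(\xi,\xi')$ is the intersection number of two classes in $H_q(X)=0$. Hence $I\subset I^\perp$.

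Conversely, let $\xi\in I^\perp$, and put $X'=\{\Phi\ge-\epsilon\}=\iota(X^\epsilon)$. The image of $\xi$ in $H_q(X',\partial X')$ pairs trivially with $H_q(X')=\iota_*H_q(X^\epsilon)$. By Lefschetz duality and excision, $\xi$ maps to zero in
\[
H_q(X',\partial X')=H_q(X,X^{-\epsilon}\cup Y).
\]
By \eqref{Y}, the group $H_q(X,X^{-\epsilon})$ injects into this group. So $\xi$ maps to zero in $H_q(X,X^{-\epsilon})$, and its boundary in $H_{q-1}(X^{-\epsilon})$ vanishes. This means that $\xi\in I$.
\end{proof}

\section{A proof of Theorem \ref{C}}

Let $n=4k-1\ge7$, and let $L\subset T^*S^n$ be a Lagrangian homotopy sphere. It is exact, being simply connected. We will give $L$ a stable framing, show that it bounds a framed manifold, and then show that this manifold has signature zero.

\subsection*{Step 1: a generating function}
By a theorem of Abouzaid, Courte, Guillermou and Kragh \cite[Theorem E]{ACGK}, $L$ has a generating function of tube type. Thus, after a fiberwise change of coordinates, there is a smooth function $f:S^n\times\R^d\to\R$ with the following properties.
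\begin{enumerate}
\item[(i)] $f(x,w)=w_1+e(x,w)$, where $e$ has compact support.
\item[(ii)] For each $x$, zero is a regular value of $f_x=f(x,\cdot)$, and $\{f_x\le0\}$ is homotopy equivalent to a sphere $S^j$.
\item[(iii)] On $\{f<0\}$ the map $\partial_wf$ is transverse to zero, and $(x,w)\mapsto(x,\partial_xf)$ maps its zero set diffeomorphically onto $L$.
\end{enumerate}
We identify $L$ with this zero set. Choose $\kappa$ such that, at all points of $L$, the numbers of negative and of nonpositive eigenvalues of $\partial_w^2f$ are within $\kappa$ of $j$.

One may stabilize $f$ to $w_1\pm t^2+\chi(t)e(x,w)$ and take $w_1\pm t^2$ as the new first coordinate (cf. \cite[Section 3]{ACGK}). Here $t$ is a new variable, and $\chi$ is a cut-off function, equal to $1$ near $0$, with $|\chi'(t)|\max|e|<2|t|$ for $t\neq0$. This preserves (i)--(iii) and $\kappa$. It raises $d$ by one, and for the minus sign it also raises $j$ by one. So we may assume that
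\begin{equation}\label{large}
\text{$j$ and $d$ are even, and $j$ and $d-2j$ are large compared with $n+\kappa$.}
\end{equation}

Choose $R>0$ such that $e$ is supported in $\{|w|<R\}$ and $f>-R$ on $L$. Let $\varphi$ be a smooth function with $\varphi=0$ on $[0,R]$, $\varphi''>0$ on $(R,\infty)$, and $\varphi'\to\infty$. Put
\[
F=f+\varphi(|w|),\qquad Z=\{F\le0\}\subset S^n\times\R^d .
\]
Each $F_x$ is proper. In $\{|w|\ge R\}$ it has a single critical point $w_*$, a nondegenerate minimum with value less than $-R$. Hence $Z\to S^n$ is a smooth bundle with compact fiber $T$. The fiberwise critical set of $F|_Z$ is
\[
C=L\sqcup(S^n\times\{w_*\}).
\]

Both $\{F_x\le0\}$ and $\{f_x\le0\}$ retract radially onto their common intersection with $\{|w|\le R\}$. So $T\simeq S^j$. Since $T$ has a handle decomposition with indices at most $j+\kappa\le d-3$, its boundary is simply connected. An embedded sphere $S^j\subset T$ has trivial normal bundle, so the $h$-cobordism theorem gives
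\[
T\cong S^j\times D^{d-j}.
\]

The map $\partial_wF$ trivializes the normal bundle of $C$ in $S^n\times\R^d$. Together with the standard stable framing of $S^n$, this gives $C$ a stable framing. The component $S^n\times\{w_*\}$ receives the standard framing.

\subsection*{Step 2: the framed manifold $L$ bounds}
Let $[L]\in\pi_n^s$ be the framed bordism class. By \eqref{bP}, $L$ bounds for some framing, so $[L]$ lies in the image of the $J$-homomorphism.

The fiberwise gradient of $F$ points outward along $\partial Z$. Hence its zero set $C\to S^n$ represents the index of the Becker-Gottlieb transfer \cite{BG} of $Z\to S^n$. This is a class in $\pi^0(S^n)=\Z\oplus\pi_n^s$, whose second component is $[L]$.

We apply the index theorem of Dwyer, Weiss and Williams \cite[Introduction and Theorem 8.5]{DWW} (see also \cite{RS}). For a smooth bundle with compact fibers whose integral homology is free, it says that the unit map $QS^0\to K(\Z)$ sends this index to the alternating sum of the classes of the local systems $H_i(T;\Z)$. These local systems are constant, because $S^n$ is simply connected. So $[L]$ maps to zero in $K_n(\Z)$.

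By Quillen \cite{Qu}, the map $\pi_{4k-1}^s\to K_{4k-1}(\Z)$ is injective on the image of $J$. Therefore $[L]=0$. Choose a compact stably framed manifold $U$ with framed boundary $L$.

\subsection*{Step 3: a multiple of the bundle $Z$ bounds}
We claim that $\pi_{n-1}\Diff(T)$ is a torsion group. Let $T'\subset T$ be the complement of an open collar. There is a fiber sequence
\[
\mathcal C(\partial T)\longrightarrow\Diff(T)\longrightarrow\operatorname{Emb}(T',\operatorname{int}T),
\]
where $\mathcal C$ denotes the space of concordances.

By general position and \eqref{large}, the space on the right has the same homotopy groups in degrees $\le n$ as the space of immersions, that is, as $\Map(S^j,S^j\times O(d))$. The groups $\pi_{n-1}$ and $\pi_{n-1+j}$ of $S^j\times O(d)$ are finite, since these degrees are even and $j>n$. So $\pi_{n-1}$ of the mapping space is finite.

For a compact manifold $V$ whose dimension and connectivity are large compared with $i$, one has
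\[
\pi_i\,\mathcal C(V)\otimes\Q\cong K_{i+2}(\Z)\otimes\Q
\]
by \cite{FH,Ig,WJR}. We take $V=\partial T=S^j\times S^{d-j-1}$ and $i=n-1$. As $K_{4k}(\Z)\otimes\Q=0$ by Borel \cite{Bo}, the claim follows.

Let $r\ge2$ annihilate the characteristic map of $Z$, and let $B$ be the complement of $r$ disjoint open disks in $S^{4k}$. Then there is a smooth $T$-bundle over $B$ which restricts to $Z$ over each of the $r$ oriented boundary spheres.

\subsection*{Step 4: the signature of $U$}
Let $E\to B$ be the fiberwise double of this bundle. Its fiber is $S^j\times S^{d-j}$. Over each boundary sphere, define a function which is $F$ on one copy of $Z$ and $-F$ on the other. It is smooth if we use $F$ as the collar coordinate in forming the double.

Its fiberwise critical set has four pieces: $S^n$, $L$, and their mirror images. The fiberwise Hessian on these pieces has index $0$, $j$, $d$ and $d-j$ respectively, up to an error of at most $\kappa$, whether or not the nullity is included. Each piece is embedded in $T^*S^n$ by $\alpha$. For $L$ and its mirror image, this is where we use that the Lagrangian is embedded. It follows that \emph{a chord over $\partial B$ always joins two different pieces}.

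Extend the function over $E$, as a product near the boundary and generically elsewhere. We use the notation of Section 4, and check the hypotheses of Lemma \ref{sign}.

(a) The four pieces have disjoint ranges of values, so $\Phi\ne0$ at the chords in $Y$. Elsewhere, being a chord with $\Phi=0$ imposes $2q+1$ conditions on a point of the $2q$ dimensional manifold $X$. So no such chord exists for a generic extension, by multijet transversality.

(b) At a chord in $Y$, the numbers of negative and of nonpositive eigenvalues of the Hessian of $\Phi|_Y$ are within $2\kappa+n$ of $d+i-i'$. Here $i$ and $i'$ are distinct elements of $\{0,j,d-j,d\}$. By \eqref{large}, both numbers exceed $q=d+2k$ or both are less than $q$.

(c) The base $B$ is simply connected and has homology only in degrees $0$ and $4k-1$. The fiber of $X\to B$ has homology only in degree $d$ and in degrees differing from $d$ by at least $\min(j,d-2j)$. So $H_q(X)=0$ by the Serre spectral sequence. Also $\partial W$ is a union of homotopy $n$-spheres, so $H_{2k}(\partial W)=0$.

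Thus $\Sign(W)=0$. The isomorphism \eqref{frame} and the standard stable framing of $S^{4k}$ give $W$ a stable framing. On each copy of $C$ in $\partial W$, this is the framing of Step 1. On the mirror copies it differs from that framing by the constant matrix $-1\in SO(d)$, which does not matter. So the framed boundary of $W$ consists of $2r$ copies of $L$ and $2r$ standard framed spheres.

Cap off $W$ with $2r$ copies of $-U$ and $2r$ disks. The result is a closed stably framed manifold, and so has signature zero. By additivity,
\[
2r\,\Sign(U)=\Sign(W)=0 .
\]
Therefore $L$ bounds a stably parallelizable manifold of signature zero. By Kervaire and Milnor \cite[Section 7]{KM}, it bounds a contractible manifold, and so it is diffeomorphic to $S^n$. This proves Theorem \ref{C}, and with it Theorem \ref{B} and Corollary \ref{corB}.

\begin{thebibliography}{AACK}

\bibitem[Ab]{Ab} M. Abouzaid, Framed bordism and Lagrangian embeddings of exotic spheres, \emph{Ann. of Math.} 175 (2012), 71--185.

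\bibitem[AACK]{AACK} M. Abouzaid, D. \'Alvarez-Gavela, S. Courte and T. Kragh, Normal invariant of nearby Lagrangians via twisted derivative, arXiv:2505.12515.

\bibitem[ACGK]{ACGK} M. Abouzaid, S. Courte, S. Guillermou and T. Kragh, Twisted generating functions and the nearby Lagrangian conjecture, \emph{Duke Math. J.} 174 (2025); arXiv:2011.13178.

\bibitem[Al]{Al} D. \'Alvarez-Gavela, Framed bordism of Lagrangian homotopy spheres via generating functions, arXiv:2606.02409.

\bibitem[AS]{AS} M. F. Atiyah and I. M. Singer, The index of elliptic operators III, \emph{Ann. of Math.} 87 (1968), 546--604.

\bibitem[BG]{BG} J. C. Becker and D. H. Gottlieb, The transfer map and fiber bundles, \emph{Topology} 14 (1975), 1--12.

\bibitem[BB]{BB} L. B\'erard-Bergery, Quelques exemples de vari\'et\'es riemanniennes o\`u toutes les g\'eod\'esiques issues d'un point sont ferm\'ees et de m\^eme longueur, suivis de quelques r\'esultats sur leur topologie, \emph{Ann. Inst. Fourier} 27 (1977), 231--249.

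\bibitem[Be]{Be} A. L. Besse, \emph{Manifolds all of whose geodesics are closed}, Springer, 1978.

\bibitem[Bo]{Bo} A. Borel, Stable real cohomology of arithmetic groups, \emph{Ann. Sci. \'Ecole Norm. Sup.} 7 (1974), 235--272.

\bibitem[Br]{Br} G. Brumfiel, The homotopy groups of $BPL$ and $PL/O$. III, \emph{Michigan Math. J.} 17 (1970), 217--224.

\bibitem[Ch]{Ch} B. Chantraine, Lagrangian concordance of Legendrian knots, \emph{Algebr. Geom. Topol.} 10 (2010), 63--85.

\bibitem[DWW]{DWW} W. Dwyer, M. Weiss and B. Williams, A parametrized index theorem for the algebraic $K$-theory Euler class, \emph{Acta Math.} 190 (2003), 1--104.

\bibitem[EK1]{EK1} J. Eells and N. H. Kuiper, Manifolds which are like projective planes, \emph{Publ. Math. IH\'ES} 14 (1962), 5--46.

\bibitem[EK2]{EK2} J. Eells and N. H. Kuiper, An invariant for certain smooth manifolds, \emph{Ann. Mat. Pura Appl.} 60 (1962), 93--110.

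\bibitem[EKS]{EKS} T. Ekholm, T. Kragh and I. Smith, Lagrangian exotic spheres, \emph{J. Topol. Anal.} 8 (2016), 375--397.

\bibitem[FH]{FH} F. T. Farrell and W. C. Hsiang, On the rational homotopy groups of the diffeomorphism groups of discs, spheres and aspherical manifolds, \emph{Proc. Sympos. Pure Math.} 32, Part 1 (1978), 325--337.

\bibitem[FR]{FR} D. Fuchs and D. Rutherford, Generating families and Legendrian contact homology in the standard contact space, \emph{J. Topol.} 4 (2011), 190--226.

\bibitem[GL]{GL} C. McA. Gordon and J. Luecke, Knots are determined by their complements, \emph{J. Amer. Math. Soc.} 2 (1989), 371--415.

\bibitem[Ig]{Ig} K. Igusa, The stability theorem for smooth pseudoisotopies, \emph{$K$-Theory} 2 (1988), 1--355.

\bibitem[KM]{KM} M. Kervaire and J. Milnor, Groups of homotopy spheres I, \emph{Ann. of Math.} 77 (1963), 504--537.

\bibitem[KS]{KS} L. Kramer and S. Stolz, A diffeomorphism classification of manifolds which are like projective planes, \emph{J. Differential Geom.} 77 (2007), 177--188.

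\bibitem[Mc]{Mc} B. McKay, Summary of progress on the Blaschke conjecture, arXiv:1309.1326.

\bibitem[Mu]{Mu} J. Mukai, The suspension order of the real even dimensional projective space, \emph{J. Math. Kyoto Univ.} 43 (2003), 755--769.

\bibitem[Qu]{Qu} D. Quillen, Letter from Quillen to Milnor on ${\rm Im}(\pi_iO\to\pi_i^s\to K_i\Z)$, \emph{Lecture Notes in Math.} 551, Springer, 1976, 182--188.

\bibitem[RS]{RS} G. Raptis and W. Steimle, Parametrized cobordism categories and the Dwyer-Weiss-Williams index theorem, \emph{J. Topol.} 10 (2017), 700--719.

\bibitem[Su]{Su} D. Sullivan, \emph{Geometric topology: localization, periodicity and Galois symmetry}, Springer, 2005.

\bibitem[TZ]{TZ} Z. Tang and W. Zhang, $\eta$-invariant and a problem of B\'erard-Bergery on the existence of closed geodesics, \emph{Adv. Math.} 254 (2014), 41--48.

\bibitem[TW]{TW} L. Taylor and B. Williams, Surgery spaces: formulae and structure, \emph{Lecture Notes in Math.} 741, Springer, 1979, 170--195.

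\bibitem[To]{To} H. Toda, Order of the identity class of a suspension space, \emph{Ann. of Math.} 78 (1963), 300--325.

\bibitem[WJR]{WJR} F. Waldhausen, B. Jahren and J. Rognes, \emph{Spaces of PL manifolds and categories of simple maps}, Ann. of Math. Stud. 186, Princeton, 2013.

\bibitem[Wa]{Wa} C. T. C. Wall, \emph{Surgery on compact manifolds}, 2nd ed., Amer. Math. Soc., 1999.

\bibitem[We]{We} J. Wermelinger, Moduli space of non-negative sectional or positive Ricci curvature metrics on sphere bundles over spheres and their quotients, arXiv:2006.13690.

\end{thebibliography}

\end{document}
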